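# State evolution is the limit of low-degree learning in multi-index models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove lower bounds on the prediction error of polynomial estimators in Gaussian multi-index models. When the sample size $n$ is proportional to the dimension $d$, no polynomial of degree $o(d)$ beats the state-evolution fixed point of Bayes approximate message passing (AMP). When the link has generative leap $k\ge2$, learning at degree $D\le cd$ requires $n\gtrsim d\,(d/D)^{k/2-1}$. A third bound holds uniformly over all links, and shows that the leap complexity of Latourelle-Vigeant and Misiakiewicz can be polynomially smaller than the low-degree recovery threshold. All three follow from one correlation inequality for orthogonally invariant polynomials.

## 1. Results

Fix $s$. A *link* is a joint law of $(y,z)$ with $z\sim N(0,I_s)$. Let $W$ be a uniformly random orthonormal $d\times s$ frame, let $x_0,\dots,x_n\sim N(0,I_d)$ be independent, and put $z_i=W^\top x_i$. For $i\ge1$, draw $y_i$ from the link given $z_i$. For a target $\varphi$ with $\mathbb E\varphi(z)^2\le1$, define
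$$\mathrm{MMSE}_D=\inf_f\ \mathbb E\,(f-\varphi(z_0))^2 .$$
Here $f$ ranges over polynomials of degree at most $D\ge1$ in $(x_0,\dots,x_n)$ whose coefficients are arbitrary measurable functions of $y_1,\dots,y_n$.

Taking $\varphi(z)=\mathbb E[y\mid z]$ gives the excess prediction risk. Subspace estimation is also covered. If $\hat P$ is a symmetric estimate of $WW^\top$, then $x_0^\top\hat Px_0-\operatorname{tr}\hat P$ predicts $|z_0|^2-s$ with error $2\,\mathbb E\|\hat P-WW^\top\|_F^2$.

A *hint of strength* $\Gamma\succeq0$ is $H=\Gamma^{1/2}z+g$, where $g\sim N(0,I_s)$ is independent. Put
$$\mathrm{mmse}(\Gamma)=\mathbb E\operatorname{Var}(\varphi(z)\mid H),\qquad \sigma=\mathbb E[z-\Gamma^{1/2}g\mid y,H],\qquad \Psi(\Gamma)=\mathbb E\,\sigma\sigma^\top .$$
The state evolution of Bayes AMP at $n/d\to\alpha$, with side information of strength $\gamma$, is
$$\Gamma_0=\gamma I,\qquad \Gamma_t=\gamma I+\alpha\Psi(\Gamma_{t-1}).\tag{1}$$
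Under the usual regularity conditions, AMP attains the error $\mathrm{mmse}(\Gamma_t)$ [A+, B+, T+]. Write $\Gamma(\gamma)=\lim_t\Gamma_t$. Following [T+], the AMP fixed point is $\Gamma_*=\lim_{\gamma\downarrow0}\Gamma(\gamma)$.

**Theorem 1 (AMP is optimal up to linear degree).** Fix a link and a target, and let $n/d\to\alpha\in(0,\infty)$. Suppose $\alpha\Psi(\bar\Gamma)\prec\bar\Gamma$. For every $\varepsilon>0$ there is $c>0$ such that
$$\liminf_{d\to\infty}\mathrm{MMSE}_{\lfloor cd\rfloor}\ \ge\ \mathrm{mmse}(\bar\Gamma)-\varepsilon .$$
In particular, if $\Gamma(\gamma)$ is finite for some $\gamma>0$, then $\liminf\mathrm{MMSE}_D\ge\mathrm{mmse}(\Gamma_*)$ for every $D=o(d)$.

No smoothness of the link or stability of the fixed point is assumed. The finiteness condition holds for every $\alpha$ whenever the mutual information $I(y;z)$ is finite (§2.1). This includes every link with finitely many labels, such as the committee machine, whose hard phase was predicted in [A+].

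**Theorem 2 (the generative leap at every degree).** Fix a link, a proper subspace $U\subset\mathbb R^s$, and $k\ge2$. Suppose $\mathbb E[p(z_{U^\perp})\mid y,z_U]=\mathbb E\,p(z_{U^\perp})$ for all polynomials $p$ of degree less than $k$. For every $\varepsilon>0$ there is $c>0$ such that
$$D\le cd,\quad n\le c\,d\,(d/D)^{k/2-1}\quad\Longrightarrow\quad \mathrm{MMSE}_D\ge\mathbb E\operatorname{Var}(\varphi(z)\mid z_U)-\varepsilon .$$

When the generative leap exponent $k^\star$ of [DLB] is at least $2$, the hypothesis holds with $k=k^\star$ for a subspace in their leap decomposition. Polynomial-time algorithms succeed with $O(d^{k^\star/2})$ samples [DLB], which matches Theorem 2 at constant degree.

**Theorem 3 (arbitrary links).** For every $s$ and $\varepsilon>0$ there is $c>0$ such that the following holds for all links and all $n,d,D,\Gamma$. Put $\ell=\log(e+n/D)$. If
$$\ell\sqrt{D/d}\le c\min\{1,\lambda_{\min}(\Gamma)\}\qquad\text{and}\qquad \frac nd\,\Psi(\Gamma)\preceq\frac c\ell\,\Gamma,$$
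then $\mathrm{MMSE}_D\ge\mathrm{mmse}(\Gamma)-\varepsilon$.

Thus, up to logarithms, degree $D$ does no better than state evolution with a free hint of strength $\sqrt{D/d}$. The link may depend on $d$.

**Corollary 4.** Let $s=1$, $\varphi(z)=z$, $y\in\{\pm1\}$, and, for large $d$,
$$\mathbb E[y\mid z]=d^{-1/4}\sin z+\tfrac14\big(\sin z-\tfrac12e^{3/2}\sin 2z\big).$$
The sample-leap complexity of [LM] is $O(d)$. However, $\mathrm{MMSE}_D\to1$ if $n=o(d^{5/4}/\log d)$ and $D=o(\sqrt d/\log^2d)$. A polynomial-time algorithm recovers $W$ from $d^{5/4}\operatorname{polylog}d$ samples.

### Previous work

*Multi-index models.* The low-degree bounds of [DPLB, DLB, LM] concern detection.

- [DPLB] obtains the curve $d^{k/2}/D^{k/2-1}$ for single-index detection.
- [DLB] treats multi-index detection at degree $O(\log^2d)$.
- [LM] treats spherically symmetric inputs at small polynomial degree. It leaves open a low-degree bound for estimation, and the recovery threshold when the first harmonic is weak.

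Statistical-query bounds appear in [DPLB, DIKR, LM]. The exact error of AMP was known to be optimal among first-order methods with a bounded number of iterations [CMW, T+].

*AMP versus polynomials.* Low-degree estimation bounds originate in [SW]. AMP optimality has been proved for the spiked Wigner model: at constant degree in [MW], at degree $o(n^{1/60})$ in [Li], and at degree $o(n)$, under a stability condition, in [FJSW]. These proofs use independent additive Gaussian noise. In a multi-index model the invariant data form a Gram matrix with Wishart noise, which is singular when $n>d$. I know of no earlier analogue of Theorem 1 for generalized linear models, even at constant degree.

*Ideas used.* We construct a dual certificate in the sense of [SoW]. Recursive certificates whose coefficients depend on the signal also appear in [FJSW]. Conditioning on a Gaussian channel at the AMP fixed point appears in [Li]. Section 6 adapts Bolthausen's conditioning technique [Bo].

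*Scope.* The theorems concern Gaussian inputs and polynomial estimators, not all efficient algorithms. The curve in Theorem 2 is the one attained for tensor PCA [WEM], but I do not prove a matching multi-index algorithm at intermediate degrees.

## 2. Preliminaries

### 2.1 Hints

A hint can be realized by scalar observations $H_l=a_l\cdot z+g_l$. Only $\Gamma=\sum_l a_la_l^\top$ matters, because $\sum_l a_lH_l$ is sufficient. Put $T=(I+\Gamma)^{1/2}$ and
$$z'=T^{-1}\Big(z-\sum_l a_lg_l\Big)=T\,(z-\mathbb E[z\mid H]).$$
Then $z'$ is standard Gaussian and independent of $H$. Let
$$\mu=\mathbb E[z'\mid y,H],\qquad V=\operatorname{Cov}(z'\mid y,H)-I,\qquad \Sigma=\operatorname{Cov}(z\mid y,H).$$
We have $\sigma=T\mu$, and therefore
$$\Psi(\Gamma)=T^2-T^2(\mathbb E\Sigma)T^2.\tag2$$
As observations are added, $\sigma=\mathbb E[z-\sum a_lg_l\mid y,H]$ is a martingale. Hence $\Psi$ is nondecreasing in the positive semidefinite order.

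We use the standard derivative formula for the MMSE matrix [PP], applied conditionally on $y$. It says that $\Gamma\mapsto\mathbb E\Sigma$ is $C^1$ on $\Gamma\succ0$, with derivative $\Delta\mapsto-\mathbb E[\Sigma\Delta\Sigma]$. Substituting in (2) gives
$$\Psi'(\Gamma)[TQT]=T\,\mathbb E[VQV]\,T.\tag3$$

If $I(y;z)<\infty$, take $\Gamma=aI$ with $a\to\infty$. The Gaussian entropy inequality and lower semicontinuity of mutual information give $\mathbb E|\mu|^2\le2I(y;z\mid H)\to0$. So $\Psi(aI)=o(a)$, and the iteration (1) stays bounded.

### 2.2 Invariance and conditioning

Averaging $f$ over simultaneous rotations of the $x_i$ does not increase its risk. We may therefore assume $f=f(y,M)$, where $M=[Z,N]$ has $n+1$ rows and $f$ is invariant under $M\mapsto MO$ for $O\in O(d)$. Here $Z$ has rows $z_i$, and $N$ is a standard Gaussian matrix independent of $(y,Z)$.

To *reveal a hint*, use the first columns of $N$ as the $g_l$. A fixed rotation turns these columns and $Z$ into $Z'$ and linear functions of $H$. Given $(y,H)$, the rows of $Z'$ are independent, and $f$ is an invariant polynomial of $Z'$ and the remaining noise columns. We can reveal $z_U$ in the same way.

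If the conditional squared correlation of $f$ and $\varphi(z_0)$ is at most $\theta$, then the conditional risk is at least $1-\theta$ times the conditional variance of $\varphi(z_0)$. So it suffices to bound correlations.

### 2.3 Fock norms

For an entire function $F$, let $\|F\|_\Sigma^2=\mathbb E|F(v)|^2$, where $v$ is a circular complex Gaussian vector with covariance $\Sigma$. Dot products are always bilinear. We use four elementary facts.

**(F1)** Different degrees are orthogonal. For a symmetric tensor $c$, $\|\langle c,v^{\otimes j}\rangle\|_\Sigma^2=j!\,\langle c,\Sigma^{\otimes j}c\rangle$.

**(F2)** For $\Sigma=I$, multiplication by $v_l$ is adjoint to $\partial_l$. Hence
$$\Big\|\sum_lv_lU_l\Big\|^2=\sum_l\|U_l\|^2+\sum_{l,l'}\langle\partial_{l'}U_l,\partial_lU_{l'}\rangle .$$
The last sum has absolute value at most $\sum_l\langle U_l,\mathcal NU_l\rangle$, where $\mathcal N$ is the degree operator in the variables summed over.

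**(F3)** $\|FG\|_\Sigma\le\|F\|_{2\Sigma}\|G\|_{2\Sigma}$. This is Cauchy–Schwarz on each coefficient, with binomial weights.

**(F4)** The function $E_z(v)=\exp(-v\cdot z+v\cdot v/2)$ satisfies $\|E_z\|_\Sigma^2\le Ce^{C\|\Sigma\||z|^2}$ when $\|\Sigma\|$ is small.

## 3. The correlation inequality

Let $z_0,\dots,z_n\in\mathbb R^s$ be independent, with everywhere finite moment generating functions, and let $z_0\sim N(0,I_s)$. We call the indices $0,\dots,n$ *sites*. Put
$$\Lambda_i(u)=\mathbb E\,e^{u\cdot z_i-u\cdot u/2}.$$

Theorem 1 needs some auxiliary variables. Let $\nu$ be an independent standard Gaussian vector, and set
$$\xi=\sum_{i\ge1}\mathcal R_iz_i,\qquad \eta=\nu+L\xi .$$
Let $\mathcal E$ be a set of extra row indices. Define a matrix $\zeta$ with $s$ columns by
$$\zeta_i=m_i+z_i\ \ \text{for sites } i,\qquad \zeta_l=m_l+L_l(\xi,\nu)\ \ \text{for } l\in\mathcal E .$$
The matrix $m$ and the linear maps $\mathcal R_i,L,L_l$ are deterministic. Let $A$ bound $|\mathcal E|$, $\dim\xi$, $\dim\nu$, $\|L\|$, $\|L_l\|$ and $\sqrt d\,\|\mathcal R_i\|$. In the *plain case*, which suffices for Theorems 2 and 3, $\xi,\nu,\mathcal E$ are absent and $m=0$.

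Let $X=[\zeta,N]$, where $N$ is an independent standard Gaussian matrix. In §§3–4, $d$ denotes the number of columns of $N$. Call a polynomial $f(\eta,X)$ *admissible* if it has degree at most $D$ and is invariant under $X\mapsto XO$ for $O\in O(s+d)$.

Put $\lambda=\sqrt{D/d}$. Choose $\delta\in(0,1/10]$, a matrix $Q\succ0$ with extreme eigenvalues $q_-\le q_+$, and radii $\beta_i$ with $\mathbb P(|z_i|>\beta_i)\le\delta$. With $w=v+v'$, define
$$\omega_i(z)=\frac{\mathbf 1\{|z|\le\beta_i\}}{\mathbb P(|z_i|\le\beta_i)},\qquad \mathcal J_{i,z}(u,v,v')=\omega_i(z)\,\Lambda_i(u+w)\,e^{u\cdot v'}E_z(w).$$
For $x\in\mathbb R^s$, let $J_x=x\cdot\nabla_u\mathcal J_{i,z}$. Let $J_x^{a,j}$ be its part of degree $a$ in $u$ and degree $j$ in $(v,v')$. Its norm is the Fock norm with covariances $\lambda I,Q,\lambda I$ for $u,v,v'$. In the plain case, set $v'=0$.

**Theorem 5.** Let $K=250s/\delta$. There are $c_1,C>0$ depending only on $(s,\delta)$, and $c_2>0$ depending also on $A$, with the following property. Suppose:

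**(a)** $q_+(1+\beta_0^2)\le c_1$ and $\lambda\le c_2q_-$.

**(b)** $\|m\|_F^2+\sum_{i\in S}\beta_i^2\le c_1dq_-$ for every set $S$ of at most $D+1$ sites.

**(c)** There are symmetric matrices $G_1,\dots,G_n$ with $\sum_iG_i\preceq(1-\delta)dQ$ such that, for all $i\ge1$ and all $x,z$,
$$x^\top G_ix\ \ge\ (1+\delta)\|J_x^{0,1}\|^2+\sum_{(a,j)\ne(0,1)}K^{1+a+j}\|J_x^{a,j}\|^2 .$$

Then every admissible $f$ and every square-integrable $\varphi$ satisfy
$$\operatorname{Cov}(\varphi(z_0),f)^2\le Cq_+\,\mathcal K\operatorname{Var}(\varphi(z_0))\operatorname{Var}(f),\qquad \mathcal K=\mathbb E\sum_{k\le D}\frac{|\xi|^{2k}}{k!}.$$

The coefficient $1+\delta$ in (c) gives the sharp constant in Theorem 1.

## 4. Proof of Theorem 5

We rewrite the covariance as $\mathbb E[U(\Theta)f]$ for a differential operator $U(\Theta)$ of small norm. Constants $C_A$ may depend on $s,\delta,A$. We choose $c_1$ small, and then $c_2$ small.

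### 4.1 Operators on invariant polynomials

Consider polynomials $p(\eta,G)$, with $G$ a symmetric matrix indexed by the rows, that have degree at most $D$ when entries of $G$ count twice. Put
$$F_p(\eta,X)=\mathbb E_{X'}\,p\big(\eta,(X+\mathrm iX')(X+\mathrm iX')^\top\big),$$
where $X'$ is standard Gaussian.

The map $P\mapsto\mathbb E P(X+\mathrm iX')$ sends monomials to Hermite polynomials. It commutes with derivatives and turns multiplication by a coordinate $x$ into $x-\partial_x$. It and its inverse preserve degree and invariance. Every invariant polynomial is a polynomial in the Gram matrix, by the first fundamental theorem for the orthogonal group. So every admissible $f$ is some $F_p$, and we fix such a $p$.

Define commuting operators $\Theta_{ll'}=(1+\mathbf 1_{l=l'})\,\partial/\partial G_{ll'}$, and write $\Theta_{ll'}F_p$ for $F_{\Theta_{ll'}p}$. In mixed expressions, the $\Theta$'s act first. If $\nabla_l$ is the gradient in $\zeta_l$, the chain rule gives
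$$\nabla_lF=\sum_{l'}(\zeta_{l'}-\nabla_{l'})\,\Theta_{ll'}F.\tag4$$

Given weights $\rho_l\ge1$, equip polynomials in $\Theta$ with the Fock norm $\|\cdot\|_\rho$ in which $\Theta_{ll'}$ has variance
$$\rho_l\rho_{l'}(1+\mathbf 1_{l=l'})/(d-D).$$
This norm increases with $\rho$. We always discard monomials of degree above $D$, since they annihilate every $p$.

**Lemma 6.** For fixed $(\eta,\zeta)$, $\ |\mathbb E_N[U(\Theta)F]|\le\|U\|_{\rho\equiv1}\,(\mathbb E_NF^2)^{1/2}$.

*Proof.* Let $\bar p(G)=\mathbb E\,p(\eta,G+(\zeta+\mathrm i\zeta')(\zeta+\mathrm i\zeta')^\top)$. Then $\mathbb E_N[U(\Theta)F]=(U(\Theta)\bar p)(0)$. Also $\mathbb E_NF^2=\|\bar p(NN^\top)\|_I^2$, a Fock norm in $N$.

Let $r$ be homogeneous of degree $k\le D/2$ in $G$. Euler's identity and (F2) give
$$2k\|r(NN^\top)\|^2=\sum_{l,c}\Big\|\sum_{l'}N_{l'c}\,(\Theta_{ll'}r)(NN^\top)\Big\|^2\ge(d-D)\sum_{l,l'}\|(\Theta_{ll'}r)(NN^\top)\|^2 .$$
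Iterate this $k$ times and sum over the homogeneous parts of $\bar p$. The result is
$$\mathbb E_NF^2\ge\sum_{\mathbf h}\frac{(d-D)^{|\mathbf h|}}{\mathbf h!\,2^{\operatorname{loops}(\mathbf h)}}\,|(\Theta^{\mathbf h}\bar p)(0)|^2,$$
where $\mathbf h$ ranges over multigraphs on the rows. The weight is $\|\Theta^{\mathbf h}\|^{-2}$, so Cauchy–Schwarz finishes the proof. ∎

### 4.2 Derivatives at conditioned rows

Let $S\supseteq\mathcal E$ be a set of rows containing at most $D+1$ sites, and let $\Pi$ be the coordinate projection onto $S$. We will condition on the sites in $S$. Define commuting operators
$$\tau_l=\zeta_l\quad(l\in S),\qquad \tau_l=m_l+t_l,\ \ t_l=z_l-\nabla_l\quad(l\notin S).$$
Put $\Theta^S=\Theta-\Theta\Pi\Theta+\Theta\Pi\Theta\Pi\Theta-\cdots$. Iterating (4) gives $\nabla_lF=\sum_{l'}\tau_{l'}\Theta^S_{ll'}F$. Differentiating repeatedly gives the following rule.

**Matching rule.** For $l_1,\dots,l_j\in S$, the tensor $(\nabla_{l_1}\otimes\cdots\otimes\nabla_{l_j})F$ is a sum over partial matchings of $\{1,\dots,j\}$. A matched pair $\{a,b\}$ contributes $\Theta^S_{l_al_b}I_s$. An unmatched index $a$ contributes $\sum_l\tau_l\Theta^S_{l_al}$, which we call a *leg at $l_a$*.

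For a family $U=(U_l)$ of polynomials, write $\|U\|_\rho^2=\sum_l\|U_l\|_\rho^2$. Coefficients may lie in a Hilbert space.

**Lemma 7.** Suppose $1\le\rho_l\le e$ on $S$, and $\rho_l=1$ off $S$.

(i) $\|\Pi\Theta^SU\|_\rho\le C_A\lambda\|U\|_\rho$.

(ii) Let $i\in S$ and $j\ge1$. Obtain $\rho'$ from $\rho$ by multiplying $\rho_i$ by $e^{1/j}$, and suppose $\rho'_i\le e$. Then
$$\|(\Theta^SU)_i\|_\rho\le(1+C_A\lambda)\sqrt{j\rho_i/d}\,\big(\|U_{S^c}\|_{\rho'}+3\|U_S\|_{\rho'}\big).$$

*Proof.* Let $\mathcal N_i$ be the degree operator in the variables of row $i$. By (F2),
$$\|(\Theta U)_i\|_\rho^2\le\sum_l\frac{\rho_i\rho_l(1+\mathbf 1_{i=l})}{d-D}\,\langle U_l,(1+\mathcal N_i)U_l\rangle_\rho .\tag5$$
Since $\sum_{i\in S}(1+\mathcal N_i)\le|S|+2D$, we get $\|\Pi\Theta\|\le C_A\lambda$. Summing a geometric series gives (i).

For (ii), write $\Theta^SU=\Theta(U-\Pi\Theta^SU)$. Apply (5) with $1+\mathcal N_i\le je^{\mathcal N_i/j}$ and $2e<9$, and then apply (i) with weights $\rho'$. ∎

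### 4.3 An identity at one site

The variable $z_i$ enters our expressions through $\zeta_i$ and through $\xi$. Treat these as separate arguments of a polynomial $\Phi(z,\hat z)$, with gradients $\partial$ and $\partial'$. Then $t_i=z-\partial$.

**Lemma 8.** As power series in $u$,
$$\mathbb E\big[(e^{u\cdot t_i}\Phi)(z_i,z_i)\big]=\mathbb E\big[(\mathcal J_{i,z_i}(u,\partial,\partial')\Phi)(z_i,z_i)\big].$$
On the right, the derivatives act only on $\Phi$.

*Proof.* It suffices to check the generating function $\Phi=e^{v\cdot z+v'\cdot\hat z}$. We have $e^{u\cdot t_i}\Phi=e^{u\cdot z-u\cdot u/2-u\cdot v}\Phi$. So the left side is $\Lambda_i(u+w)e^{u\cdot v'+w\cdot w/2}$. The right side is the same, because $\mathbb E\,\omega_i(z_i)=1$. ∎

### 4.4 The certificate

Let $\mathcal H$ be the space of polynomials in $(\xi,\nu)$, with $\xi$ treated as a formal variable. Declare the elements $\xi^{\mathbf a}\mathrm{He}_{\mathbf b}(\nu)$ orthogonal, with squared norms $\mathbf a!\,\mathbf b!$. On polynomials of degree $O(D)$, differentiation and multiplication by a coordinate have norm $O(\sqrt D)$.

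Let $\mathbf i=(i_1,\dots,i_k)$ be a list of sites outside $S$, with repetitions allowed. Put $t_{\mathbf i}=t_{i_1}\otimes\cdots\otimes t_{i_k}$. For $Y\in(\mathbb R^s)^{\otimes k}\otimes\mathcal H$, define $\|Y\|_{\mathbf i}^2$ by the tensor product of the following quadratic forms:

- the first occurrence of a site $l$ has weight $G_l$;
- an occurrence preceded by $a\ge1$ occurrences of the same site has weight $(a/\lambda)I$.

Write $\|\cdot\|_S$ for the norm on $\mathcal H[\Theta]$ with $\rho=e$ on $S$ and $\rho=1$ elsewhere.

**Proposition 9.** Let $S\supseteq\mathcal E\cup\{0\}$. Fix values $z_l$ with $|z_l|\le\beta_l$ for the sites in $S$. Let $b\ge0$ satisfy
$$|S\setminus\mathcal E|+|\mathbf i|+b\le D+1,\qquad \deg_\xi Y\le D-b .$$
There is $U\in\mathcal H[\Theta]$, with coefficients depending on $z$ and $\deg_\xi U\le D$, such that $\sup_z\|U\|_S\le\|Y\|_{\mathbf i}$ and
$$\mathbb E[\langle Y,t_{\mathbf i}\rangle F\mid z_S]=\mathbb E[UF\mid z_S]$$
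for every $F=F_p$ with $\deg_Gp\le b$.

We call $U$ a *certificate* for the expression on the left.

*Proof.* We use downward induction on $S$. If the list is empty, take $U=Y$.

Otherwise, let $i=i_1$ occur $a+1$ times. Let $\mathbf i'$ be the list with these occurrences deleted, and let $S'=S\cup\{i\}$. Discard the components of $Y$ of Hermite degree above $D$ in $\nu$. They are orthogonal to $t_{\mathbf i}F$ for each fixed $z$.

**Step 1: remove $t_i$.** Lemma 8 replaces $t_i^{\otimes(a+1)}$ by derivatives $(\partial,\partial')^{\otimes j}$ with $j\le2D$. These act on the product of $t_{\mathbf i'}F$ with the $\mathcal H$-valued coefficient. Denote the coefficient tensor at order $j$ by
$$Y_j\in(\mathbb R^s)^{\otimes|\mathbf i'|}\otimes\operatorname{Sym}^j(\mathbb R^{2s})\otimes\mathcal H .$$
It depends on $z_i$ and vanishes unless $|z_i|\le\beta_i$. We now condition on $z_i$. Give each of the $j$ derivative slots the weight $Q\oplus\lambda I$.

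We claim that the order-$j$ term has a certificate $U^{(j)}$ with
$$\|U^{(j)}\|_S\le\varkappa_j\|Y_j\|,\qquad \varkappa_0=\varkappa_1=1,\qquad \varkappa_j=11^j\sqrt{j!}\quad(j\ge2).\tag6$$

**Step 2: expand the derivatives.** A coordinate of $\partial'$ differentiates in $\xi$ along a column $r$ of $\mathcal R_i$. On functions of $(\eta,\zeta)$, it equals
$$(Lr)\cdot\nabla_\nu+\sum_{l\in\mathcal E}L_l(r,-Lr)\cdot\nabla_l,$$
where $\nabla_\nu$ is the total derivative at fixed $z$.

Integrate the $\nu$-derivatives by parts. Each $\partial'$ then becomes a sum of two commuting pieces. The first is the operator $r\cdot\nabla_\xi+(Lr)\cdot(\nu-\nabla_\nu)$ on $\mathcal H$, of norm at most $C_A\lambda$. The second is a combination of the $\nabla_l$, $l\in\mathcal E$, with coefficients at most $C_A/\sqrt d$.

Apply the matching rule for $S'$. Each slot becomes one of four things: an operator on $\mathcal H$, half of a matched pair, a leg at an extra row, or a leg at $i$. There are at most $4^jj^{p}$ such patterns with $p$ pairs.

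Within a leg, a factor $t_l$ appends $l$ to the list. Every other part of $\tau_l$ is absorbed into the coefficient tensor. Each leg or pair lowers the available degree $b$ by one, and terms with negative available degree vanish. Each leg raises the list length and the $\xi$-degree by at most one. So the induction hypothesis for $S'$ applies to every resulting term. Multiplying those certificates by the corresponding entries of $\Theta^{S'}$ and summing defines $U^{(j)}$.

**Step 3: prove (6).** Fix a pattern. Apply its operators on $\mathcal H$ first, then sum its legs one at a time, starting with the innermost.

Suppose the sums already performed give certificates of norm at most $B$ times the weighted norm of their input tensor. Initially $B=1$. For the next leg, with input tensor $Y'$, let $U_l$ be the certificate obtained by contracting that leg's slot with $\tau_l$. Giving this slot the weight $Q$, we have
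$$\|U_{S'^c}\|+3\|U_{S'}\|\le(1-\delta/3)\sqrt d\,B\,\|Y'\|.\tag7$$
To see this, note that the weights created by appending the possible sites $l$ sum to at most
$$\sum_lG_l+\frac{D+1}{\lambda}I\preceq(1-\delta+2c_2)\,dQ .$$
The other parts of $\tau_l$ are $m_l$, the conditioned values $z_l$, and $L_l(\xi,\nu)$. By (b), together they contribute at most $(7\sqrt{c_1}+C_A\lambda/\sqrt{q_-})\sqrt d\,B\|Y'\|$. The triangle inequality gives (7).

Use $d^{-1/2}\le\lambda$. Relative to the slot weight $Q\oplus\lambda I$, the four operations multiply the norm bound by at most the following factors.

| Operation | Factor | Reason |
|---|---|---|
| operator on $\mathcal H$ | $C_A\sqrt\lambda$ | Step 2 |
| matched pair | $C_A\lambda/q_-$ | Lemma 7(i) |
| leg at an extra row | $C_A\sqrt\lambda$ | Lemma 7(i) and (7) |
| leg at $i$ | $(1-\delta/4)\sqrt{j\rho_i}$ | Lemma 7(ii) and (7) |

The induction hypothesis has $\rho_i=e$. Each leg at $i$ lowers $\rho_i$ by the factor $e^{1/j}$, and the table shows the lowered value. There are at most $j$ such legs, so we end with $\rho_i\ge1$, as $\|\cdot\|_S$ requires.

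For $j=0$ there is nothing to prove. For $j=1$, the total factor is at most $1-\delta/4+C_A\sqrt\lambda\le1$. For $j\ge2$, the first three factors in the table are at most $1$. For each of the $4^j$ assignments of slot types, the sum over matchings is therefore at most $j^p(ej)^{(j-2p)/2}\le(ej)^{j/2}$. Since $4^j(ej)^{j/2}\le11^j\sqrt{j!}$, this proves (6).

**Step 4: sum over $j$.** Every coordinate derivative of order $a$ satisfies
$$\|\partial_u^{\mathbf a}J_x^{a,j}\|^2\le a!\,\lambda^{-a}\|J_x^{a,j}\|^2 .$$
The $a$ repeated occurrences of $i$ carry exactly the weight $a!\lambda^{-a}$. By (F1), and Cauchy–Schwarz over their $s^a$ index values,
$$j!\,\|Y_j\|^2\le s^a\|Y\|_{(j)}^2 .$$
Here $\|\cdot\|_{(j)}$ is $\|\cdot\|_{\mathbf i}$ with $G_i$ replaced by the quadratic form $x\mapsto\|J_x^{a,j}\|^2$.

Take $\pi_j=\delta2^{-j-2}$, except that $\pi_1=1/(1+\delta)$ when $a=0$. Then $\sum_j\pi_j\le1$. Hypothesis (c) and the choice of $K$ give
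$$\Big(\sum_j\varkappa_j\|Y_j\|\Big)^2\le\sum_j\pi_j^{-1}\varkappa_j^2\|Y_j\|^2\le\|Y\|_{\mathbf i}^2 .$$
So $U=\sum_jU^{(j)}$ is the required certificate. ∎

### 4.5 Conclusion

Center $\varphi$ and $f$. Put $\Lambda_\varphi(v)=\mathbb E\,\varphi(z_0)e^{v\cdot z_0-v\cdot v/2}$. The Hermite expansion gives $\|\Lambda_\varphi\|_\Sigma^2\le\|\Sigma\|\operatorname{Var}\varphi$ for $\Sigma\preceq I$.

Let $J=\omega_0(z_0)\Lambda_\varphi E_{z_0}$. Checking exponentials, as in Lemma 8, gives $\mathbb E[\varphi f]=\mathbb E[J(\nabla_0)f]$. Apply Steps 2 and 3 with $S=\mathcal E$, $i=0$, $b=D$ and the empty list. We obtain $\mathbb E[\varphi f]=\mathbb E[Uf]$. If $J^j$ is the degree-$j$ part of $J$, then (F3), (F4) and (a) give
$$\|U\|_{\mathcal E}\le\sum_j11^j\|J^j\|_Q\le\sqrt2\,\|J\|_{242Q}\le C\sqrt{q_+\operatorname{Var}\varphi}$$
for every $z$.

Now evaluate the formal variable $\xi$. Cauchy–Schwarz gives
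$$\mathbb E_\nu\|U(\xi,\nu)\|_{\rho\equiv1}^2\le\|U\|_{\mathcal E}^2\sum_{k\le D}|\xi|^{2k}/k! .$$
Lemma 6 and one more application of Cauchy–Schwarz prove Theorem 5. ∎

## 5. Proofs of Theorems 2 and 3 and Corollary 4

After revealing $z_U$ or a hint, we have a new link whose label includes the revealed information. Call it $(y,z)$ again. Condition on all labels and revealed information, and apply the plain case of Theorem 5 with $\delta=1/10$. At least $d-2s\ge d/2$ noise columns remain, which affects only constants.

Define
$$\Xi=\mathbb E[e^{|z|^2/16}\mid y],\qquad \beta^2=16\log(\Xi/\delta).\tag8$$
These radii are valid by Markov's inequality, and $\mathbb E\,\Xi^2\le C$. The test row has constant $\beta_0$. If $\sum_i\Xi_i\le C'n$, concavity of the logarithm gives
$$\max_{|S|\le D+1}\sum_{i\in S}\beta_i^2\le C''D\ell .\tag9$$

Put
$$B_x(w)=x\cdot\nabla\Lambda(w)=\mathbb E\big[x\cdot(z-w)\,e^{w\cdot z-w\cdot w/2}\mid y\big].$$
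Then $J_x=\omega(z)B_x(u+v)E_z(v)$. By (F3) and (F4), when $\lambda\le q_-$ and $q_+$ is small, we may take
$$x^\top Gx=Ce^{Cq_+\beta^2}\|B_x\|_{4KQ}^2 .$$

Apply Markov's inequality to $\sum_i\Xi_i$ and to $\operatorname{tr}(Q^{-1}\sum_iG_i)$. These sums are independent of the test row. It follows that there is $c_3=c_3(s,\varepsilon)>0$ for which the conditions
$$q_+\le c_3,\qquad \lambda+\lambda^2\ell\le c_3q_-,\qquad n\,\mathbb EG\preceq c_3dQ\tag{10}$$
imply $\mathrm{MMSE}_D\ge\mathbb E\operatorname{Var}(\varphi\mid\text{revealed information})-\varepsilon$.

**Proof of Theorem 2.** Reveal $z_U$, and take $Q=qI$ with $q=C_0\lambda$. Since $n/D\le\lambda^{-k}$, the product $\lambda\ell$ is bounded. So the first two conditions in (10) hold when $C_0$ is large and then $c$ is small.

By hypothesis, $B_x$ has no terms of degree below $k-1$. For a small constant $\kappa$, Jensen's inequality and Gaussian integration give $\|B_x\|_{\kappa I}^2\le C\Xi|x|^2$. Hence
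$$\|B_x\|_{4KQ}^2\le C(4Kq/\kappa)^{k-1}\,\Xi\,|x|^2 .$$
Also $e^{Cq\beta^2}\le C\Xi$. Therefore $\mathbb EG\preceq Cq^{k-1}I$, and the last condition in (10) follows from $n\le cd\lambda^{2-k}$. ∎

**Proof of Theorem 3.** Reveal a hint of strength $\Gamma/2$, and put $T^2=I+\Gamma/2$. A further hint $\Gamma/2$ on $z$ is a hint $\tilde\Gamma=T^{-1}(\Gamma/2)T^{-1}$ on $z'$. By (2), the new link satisfies $\tilde\Psi(\tilde\Gamma)=T^{-1}\Psi(\Gamma)T^{-1}$. Thus
$$\frac{\ell\lambda}{3c}I\preceq\tilde\Gamma\preceq I,\qquad \frac nd\tilde\Psi(\tilde\Gamma)\preceq\frac{2c}\ell\tilde\Gamma .$$

Let $H$ and $\sigma$ now refer to the new link with hint $\tilde\Gamma$. Integrating out the hint noise gives
$$B_x(\tilde\Gamma^{1/2}v)=\mathbb E\big[(x\cdot\sigma)\,e^{v\cdot H-v^\top(I+\tilde\Gamma)v/2}\mid y\big].$$
Take $Q=\kappa\tilde\Gamma/(4K)$ with $\kappa=c'/\ell$. Jensen's inequality and Gaussian integration in $v$ give
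$$x^\top(\mathbb EG)x\le C\,\mathbb E\big[(x\cdot\sigma)^2e^{C\kappa(|H|^2+\beta^2)}\big].$$

Uniformly over links, $|H|^2+\beta^2$ has an exponential tail and $\mathbb E|\sigma|^4\le C$. Split the expectation at $|H|^2+\beta^2=1/\kappa$. For small $c'$, this gives
$$\mathbb EG\preceq C\tilde\Psi(\tilde\Gamma)+e^{-\ell}I .$$
Since $ne^{-\ell}\le D=\lambda^2d$, all of (10) holds when $c'$ is small and then $c\ll c'$. Finally, $\mathrm{mmse}(\Gamma/2)\ge\mathrm{mmse}(\Gamma)$. ∎

**Proof of Corollary 4.** Let $h(z)=\mathbb E[y\mid z]$. It is odd, $|h|\le0.9$, $\mathbb Eh'\asymp d^{-1/4}$, and $\mathbb Eh'''\asymp1$. The first harmonic coefficient of [LM] has squared norm at least of order $(\mathbb E\,yz)^2\asymp d^{-1/2}$. So their sample leap is $O(d^{1/2}/d^{-1/2})=O(d)$.

Write $\mathbb E[y\mid H]=\bar h(\mathbb E[z\mid H])$. Gaussian integration by parts gives $\sigma=y\bar h'/(1+y\bar h)$. Expanding $\bar h'$ in Hermite polynomials gives $\Psi(\Gamma)\le C(d^{-1/2}+\Gamma^2)$ for $\Gamma\le1$. Theorem 3 with $\Gamma=d^{-1/4}$ proves the lower bound.

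For the algorithm, use $O(\log d)$ fresh batches of size $n_0=d^{5/4}\log^4d$. Put $\epsilon_0=\sqrt{d/n_0}\,\log d$. First average $yx$, whose mean is $(\mathbb Eh')W$, and normalize. Given a unit vector $v$ with overlap $a=v\cdot W$, next average
$$y\,\big[\mathrm{He}_2(v\cdot x)(I-vv^\top)x+\mathrm{He}_3(v\cdot x)\,v\big],$$
whose mean is $(\mathbb Eh''')a^2W$, and normalize.

By Chebyshev's inequality, with probability $1-o(1)$ every batch has error $O(\epsilon_0)$ in norm and $O(\epsilon_0/\sqrt d)$ along $W$. The initial overlap is at least of order $d^{-1/4}/\epsilon_0\gg\epsilon_0$. Each step gives overlap at least of order $\min\{1,a^2/\epsilon_0\}$. So the overlap at least doubles until it is of constant order, and one further step makes it $1-o(1)$. ∎

## 6. Proof of Theorem 1

Revealing a hint leaves the hidden rows with nonzero means, which are too large for Theorem 5. We cancel these means using part of the noise in the data.

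### Step 1: a stable fixed point

For small $\gamma>0$, the iteration (1) increases, stays below $\bar\Gamma$, and converges to a fixed point $\Gamma(\gamma)$. The map $\gamma\mapsto\Gamma(\gamma)$ is nondecreasing, so it is differentiable almost everywhere.

Fix such a $\gamma$. The derivative $\Delta\succeq0$ satisfies $\Delta=I+\alpha\Psi'(\Gamma(\gamma))[\Delta]$. Hence $\Delta\succeq I$ and $\alpha\Psi'(\Gamma(\gamma))[\Delta]\prec\Delta$.

By continuity and (3), there is $\delta\in(0,1/10)$ such that, for all large $t$ and all $\theta>0$,
$$\alpha\,\mathbb E[VQV]\preceq(1-10\delta)Q,\qquad Q=\theta\,T^{-1}\Delta T^{-1}.\tag{11}$$
Here $T$ and $V$ correspond to $\Gamma_t$. Both $q_-$ and $q_+$ are of order $\theta$, uniformly in $t$.

We choose the remaining parameters in this order: $\theta$ small, a noise fraction $\kappa$ small, $t$ large, a truncation level large, $A$ large, and $c$ small. None depends on $d$. Below, $C$ does not depend on these choices.

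### Step 2: hints that follow state evolution

We build observations $H_l=a_l\cdot z+g_l$ in batches $0,\dots,t$. Batch $0$ has $a_l=\sqrt\gamma\,e_l$ for $l\le s$. Let $\sigma_j$ be the vector $\sigma$ after batch $j$, and put $\sigma_{-1}=0$. For $j\ge1$, define batch $j$ by writing
$$\sqrt\alpha\,(\sigma_{j-1}-\sigma_{j-2})=\sum_{l\in\text{batch }j}a_l\psi_l,$$
where the $\psi_l$ form an orthonormal basis in $L^2$ for the span of the coordinates of the left side.

By the martingale property, all the $\psi_l$ are orthonormal. The total strength after batch $j$ is $\gamma I+\alpha\,\mathbb E\sigma_{j-1}\sigma_{j-1}^\top=\Gamma_j$. Let $h$ be the number of observations, and put $b_l=T^{-1}a_l$. Then
$$\sum_l|b_l|^2\le s,\qquad \mu-\alpha^{-1/2}\sum_{l>s}b_l\psi_l=T^{-1}(\sigma_t-\sigma_{t-1}).$$
The last expression tends to zero in $L^2$ as $t\to\infty$.

From now on, $g_l$ and $H_l$ denote columns indexed by $0,\dots,n$, and $\mu$ is the matrix of conditional means of $Z'$. Its row $0$ is zero, since the test point has no label.

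Truncate each $\psi_l$, evaluate it on the training samples, and put $0$ in row $0$. Apply Gram–Schmidt in order to obtain orthonormal vectors $r_l$ for $s<l\le h$. On the vanishing-probability event of degeneracy, use any fixed rule to choose the next orthonormal vector with zero in row $0$.

Each $r_l$ depends only on $y,H_1,\dots,H_{l-1}$. By the law of large numbers, with probability tending to one,
$$\max_l\|r_l\|_\infty=O(d^{-1/2}),\qquad \Big\|\mu-\sqrt d\sum_{l>s}r_lb_l^\top\Big\|_F\le\kappa\sqrt d .\tag{12}$$
Put $R_l=[r_{s+1},\dots,r_l]$, $R=R_h$ and $P=I-RR^\top$.

### Step 3: an exact representation of the data

We claim that, jointly with $(y,Z)$ and up to a right rotation of $N$, the matrix $[Z,N]$ has the law of
$$\big[\,Z,\ \hat g_1,\dots,\hat g_h,\ P\bar N+\sqrt\kappa\,RN'\,\big].\tag{13}$$
Here $\hat g_l=g_l$ for $l\le s$, and for $l>s$,
$$\hat g_l=g_l+R_l(\sqrt\kappa\,\nu_l-R_l^\top g_l)+\sqrt{1-\kappa}\,\chi_lr_l .$$
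The variables $g_l,\nu_l,\bar N,N'$ are standard Gaussian, and $\chi_l$ has the chi distribution with $d-s-l+1$ degrees of freedom. They are mutually independent and independent of $(y,Z)$.

To prove this, expose the columns in order. Put $S_l=I-(1-\sqrt\kappa)R_lR_l^\top$, with $S_s=I$. Before step $l>s$, the unexposed block has the form $S_{l-1}\tilde N$, with $\tilde N$ standard Gaussian and independent of the past.

Given the past, comparing column covariances shows that this block has the law of
$$S_lN^*+\sqrt{1-\kappa}\,r_lw^\top,$$
with $N^*$ and $w$ independent and standard Gaussian. Rotate on the right so that $w$ becomes $\chi_le_1$. The matrix $N^*$ remains standard Gaussian and independent of $\chi_l$.

The first column now has the conditional law of $\hat g_l$, and the other columns have the form needed for the next step. At the end, $S_h\tilde N$ has the law of $P\bar N+\sqrt\kappa RN'$. This proves (13).

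### Step 4: reduction to Theorem 5

Condition on the $\sigma$-field $\mathcal S$ generated by $(y,H,\chi)$. The matrix $R$ is then known, and $\tilde Z=Z'-\mu$ has independent centered rows. These rows are our sites.

Since $g_l-\mathbb E[g_l\mid\mathcal S]=-\tilde Zb_l$, we have $\hat g_l-g_l=\sqrt\kappa R_l\eta_l+w_l$ for $l>s$, where
$$\eta_l=\nu_l+\kappa^{-1/2}R_l^\top\tilde Zb_l,\qquad w_l=\sqrt{1-\kappa}\,\chi_lr_l-R_l\,\mathbb E[R_l^\top g_l\mid\mathcal S].$$
The vector $w_l$ is $\mathcal S$-measurable. Unconditionally, $R_l^\top g_l$ is standard Gaussian, so $|w_l-\sqrt{(1-\kappa)d}\,r_l|=O_{\mathbb P}(1)$.

Apply the fixed rotation of §2.2 to the first $s+h$ columns of (13). Then $h$ columns become linear combinations of the vectors $H_l+\hat g_l-g_l$. These are known affine functions of $\eta=(\eta_l)$.

The other $s$ columns become $Z'-\sum_l(\hat g_l-g_l)b_l^\top$. Together with the remaining noise columns, they equal $[P,\sqrt\kappa R]\,X$, where
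$$X=\begin{bmatrix}\tilde Z+P\mu&\bar N\\ \zeta_{\mathcal E}&N'\end{bmatrix},\qquad \zeta_{\mathcal E}=\kappa^{-1/2}R^\top\Big(\tilde Z+\mu-\sum_{l>s}(\sqrt\kappa R_l\eta_l+w_l)b_l^\top\Big).$$

So, given $\mathcal S$, the estimator is an admissible polynomial of $(\eta,X)$. This is the setting of §3, with $\xi=R^\top\tilde Z/A_1$ for a constant $A_1$ chosen below, and with $d-s-h$ noise columns. By (12), $A$ can be taken constant.

The offset $m$ has blocks $P\mu$ and $\kappa^{-1/2}R^\top(\mu-\sum_lw_lb_l^\top)$. By (12), with probability tending to one,
$$\|m\|_F\le\kappa^{-1/2}\Big\|\mu-\sum_{l>s}w_lb_l^\top\Big\|_F\le C\sqrt{\kappa d}.\tag{14}$$

### Step 5: checking the hypotheses

Define $\Xi_i$ and $\beta_i$ as in (8), using the conditional law of $\tilde z_i$. Jensen's inequality gives $\mathbb E\,\Xi_i\le\mathbb Ee^{|z'|^2/4}=2^{s/2}$.

Condition (a) holds when $\theta$ and $c$ are small. By (9) and (14), condition (b) holds with probability tending to one when $\kappa$ and $c$ are small.

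For (c), the sites are centered, so $J_x$ has no constant term. Its linear part is
$$\omega_i(z)\big(x^\top V_i(u+v+v')+x\cdot v'\big),$$
and $\|V_i\|^2\le C\Xi_i$. If all three covariances are a small constant times $I$, Jensen's inequality and Gaussian integration bound the squared Fock norm of $J_x$ by $C\Xi_i|x|^2$. By scaling, the terms of total degree at least two contribute at most $Cq_+^2\Xi_i|x|^2$ to (c).

Since $(1+\delta)(1-\delta)^{-2}\le1+4\delta$, we may take
$$G_i=(1+4\delta)V_iQV_i+C(\lambda+q_+^2)\,\Xi_iI .$$
The law of large numbers and (11) give
$$\frac1d\sum_iG_i\preceq(1-6\delta)Q+C(\lambda+q_+^2)I+o_{\mathbb P}(1)\,I .$$
This proves (c) with probability tending to one, when $\theta$ and $c$ are small.

It remains to bound $\mathcal K$. Let $\Omega\in\mathcal S$ be the event on which all these estimates hold. On $\Omega$, the entries of $R$ are $O(d^{-1/2})$. Symmetrization and Khintchine's inequality therefore give
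$$\mathbb E\big[\|R^\top\tilde Z\|_F^{2k}\mid\mathcal S\big]\le(A_2k/d)^k\,\mathbb E\big[\|Z'\|_F^{2k}\mid\mathcal S\big]$$
for a constant $A_2$ independent of $A_1$. Unconditionally, $Z'$ is standard Gaussian, so $\mathbb E\|Z'\|_F^{2k}\le((n+1)s+2k)^k$. Since $k\le D\le d$, a large $A_1$ gives $\mathbb E[\mathbf 1_\Omega\mathcal K]\le2$.

Both $\Omega$ and $\mathcal K$ are independent of the test point's hints. Theorem 5 and §2.2 now yield
$$\mathrm{MMSE}_{\lfloor cd\rfloor}\ge\mathrm{mmse}(\Gamma_t)\,\big(\mathbb P(\Omega)-2Cq_+\big).$$
We have $\mathbb P(\Omega)\to1$, $\Gamma_t\preceq\bar\Gamma$ and $q_+=O(\theta)$. This proves the first assertion of Theorem 1.

For the second, take $\bar\Gamma=\Gamma(\gamma)$, which satisfies $\alpha\Psi(\bar\Gamma)=\bar\Gamma-\gamma I$. Let $\gamma\downarrow0$ and use the continuity of $\mathrm{mmse}$. ∎
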